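\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\bP{\mathbb P}\def\bQ{\mathbb Q}
\def\cX{\mathcal X}\def\cT{\mathcal T}\def\cH{\mathcal H}
\def\cD{\mathcal D}\def\cA{\mathcal A}\def\cJ{\mathcal J}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cB{\mathcal B}
\def\sR{\mathsf R}\def\sD{\mathsf D}\def\sd{\mathsf d}\def\sfc{\mathsf c}
\def\PP{\mathbf P}\def\KK{\mathbf K}\def\fm{\mathfrak m}
\def\bn{\overline\nabla}\def\eps{\varepsilon}
\def\fin{f_{\rm in}}
\def\Div{\operatorname{Div}}\def\Sol{\operatorname{Sol}}
\newcommand{\dd}{\,{\rm d}}

\title[From particles to the inhomogeneous Landau equation]{From particles to the inhomogeneous Landau equation: global derivation and large deviations}
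\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We derive the spatially inhomogeneous Landau equation with Coulomb potential from a conservative stochastic particle system, globally in time and for arbitrary data of finite energy and entropy. The range of the collisions and the velocity cut-off may vanish like a small power of the number of particles. The empirical measure concentrates on renormalised solutions in the sense of Villani. The exponential cost of following a prescribed smooth curve is exactly the variational functional of the GENERIC structure of the equation. The same argument gives the localisation limit from fuzzy Landau equations to the classical one.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the spatially inhomogeneous \emph{Landau equation} with Coulomb potential,
\begin{equation}\label{Landau}
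\partial_tf+v\cdot\nabla_xf=Q(f,f):=\nabla_v\cdot\int_{\R^3}|z|^{-1}\Pi_{z^\perp}\big(f_*\nabla_vf-f\nabla_{v_*}f_*\big)\dd v_*,
\end{equation}
with initial datum $\fin$. Here $t\in[0,T]$ with $T>0$ arbitrary, $y=(x,v)\in\cX:=\T^3\times\R^3$, $z=v-v_*$, $f_*=f(t,x,v_*)$, and $\Pi_{z^\perp}$ is the orthogonal projection onto $z^\perp$.

Duong and He \cite{DH25} introduced a \emph{fuzzy} version of \eqref{Landau}, in which collision partners need not occupy the same position. With a velocity cut-off, it reads
\begin{equation}\label{fuzzy}
\partial_tf+v\cdot\nabla_xf=\nabla_v\cdot\int_{\cX}k\,|z|^2\Pi_{z^\perp}\big(f_*\nabla_vf-f\nabla_{v_*}f_*\big)\dd y_*,
\end{equation}
where now $f_*=f(t,y_*)$ and
\[
k(y,y_*)=\kappa_\sigma(x-x_*)\,\alpha_\eps(z),\qquad \alpha_\eps(z)=(\eps^2+|z|^2)^{-3/2}.
\]
The spatial kernel $\kappa_\sigma$ has unit mass and range $\sigma$; see Section~\ref{sec:kernel}. For a fixed spatial kernel, Duong and He characterised solutions as the zeros of a functional coming from the GENERIC formalism. They single out two further problems: to give this structure a rigorous meaning for \eqref{Landau}, and to pass from the fuzzy equation to the classical one. The obstacle in both is that the physical bounds do not make $f(x,v)f(x,v_*)$ integrable.

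We approach these problems through $N$ particles $Y_i=(X_i,V_i)$ solving
\begin{equation}\label{particles}
\dd X_i=V_i\dd t,\qquad
\dd V_i=\sqrt{\tfrac2N}\sum_{j\ne i}\sqrt{k(Y_i,Y_j)}\;(V_i-V_j)\times\circ\dd B_{ij}.
\end{equation}
The $B_{ij}=B_{ji}$, $i<j$, are independent Brownian motions in $\R^3$, and the $Y_i(0)$ are independent with law $\fin$. Total momentum and energy are conserved along every trajectory. We write $\bP^N$ for the law of the system and $\mu^N_t=\frac1N\sum_i\delta_{Y_i(t)}$, and we let $N\to\infty$ and $\sigma,\eps\to0$ together.

Section~\ref{sec:generic} recalls the variational functional, Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:main} states the results.

\subsection{GENERIC structure}\label{sec:generic}
We use the cross-product form of the Landau gradient from \cite{DH26}. Put $\cT=\partial_t+v\cdot\nabla_x$, $\alpha=\alpha_0=|z|^{-3}$, and
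\[
\sR=z\times(\nabla_v-\nabla_{v_*}),\qquad \bn\phi=\sR(\phi+\phi_*).
\]
For a field $W(t,x,v,v_*)\in\R^3$ that is symmetric in $(v,v_*)$, put
\[
\Div W=\int\sR\cdot W\dd v_*=\nabla_v\cdot\int W\times z\dd v_*,
\quad\text{so that}\quad \int\phi\Div W=-\frac12\int W\cdot\bn\phi .
\]
Then \eqref{Landau} is the transport grazing rate equation
\begin{equation}\label{TGRE}
\cT f+\Div W=0
\end{equation}
with the grazing rate $W=-\alpha\sR(ff_*)$. The entropy, the entropy dissipation and the action are
\[
\cH(f)=\int f\log f,\qquad
\cD(f)=\frac12\int\alpha\frac{|\sR(ff_*)|^2}{ff_*},\qquad
\cA(f,W)=\frac12\int\frac{|W|^2}{\alpha ff_*}.
\]
The last two integrals are over $(x,v,v_*)$. For solutions $(f,W)$ of \eqref{TGRE}, the GENERIC functional of \eqref{Landau} is
\begin{equation}\label{J}
\cJ_T(f,W)=\cH(f_T)-\cH(f_0)+\frac12\int_0^T\big(\cD(f_t)+\cA(f_t,W_t)\big)\dd t .
\end{equation}
This is the functional of \cite{DH25} with the spatial kernel replaced by a Dirac mass.

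\subsection{Related work}\label{sec:related}
For general large data, the global solutions known for \eqref{Landau} are the renormalised solutions with defect measure of Villani \cite{Vil96}; see also \cite{Lio94,AV04}. For the fuzzy equation, global smooth solutions are constructed in \cite{GGPTZ25} for a range of soft potentials. Erbar and He \cite{EH25} proved the localisation limit for a fuzzy Boltzmann equation with angular cut-off.

Without positions, \eqref{particles} is Kac's particle system for the homogeneous Landau equation. Its convergence is known for hard potentials \cite{FG17} and for the Coulomb potential \cite{FW25,Tab25,FW26}. These proofs use regularity and uniqueness properties of the limit that are not available for \eqref{Landau}. For the Boltzmann equation, Rezakhanlou \cite{Rez04} derived DiPerna--Lions solutions from a stochastic hard sphere model. We know of no global, large-data derivation of \eqref{Landau} from particles.

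The link between GENERIC functionals and large deviations was made in \cite{DPZ13} for the Vlasov--Fokker--Planck equation. The homogeneous version of \eqref{J} is studied in \cite{CDDW24,DH26}. The corresponding rate function was computed formally by Feliachi and Bouchet \cite{FB21}, and \cite{DHW26} proposes an approach to it through stochastic equations. For Boltzmann-type models there are rigorous results for discrete velocities in one dimension \cite{Rez98}, for Kac's walk \cite{Hey21,BBBC22}, and for hard spheres on short time intervals \cite{BGSS23}. In those works, as here, the upper and lower bounds are matched on a class of sufficiently regular curves.

\subsection{Main results}\label{sec:main}
Let $\cP$ be the space of probability measures on $\cX$. We equip it with the Wasserstein distance $d$ for the cost $\min(1,|y-y'|)$, which metrises weak convergence. On $C([0,T];\cP)$ we use $\sd(\mu,\nu)=\sup_td(\mu_t,\nu_t)$. We denote by $\Sol_T(\fin)$ the set of renormalised solutions of \eqref{Landau} with defect measure that satisfy the energy and entropy inequalities; see Definition~\ref{def:sol}.

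\begin{assumption}\label{ass}
The datum $\fin$ is a probability density with $\int\fin(|v|^2+|\log\fin|)<\infty$. The parameters $\sigma_N,\eps_N\in(0,1)$ tend to zero, and $\min(\sigma_N,\eps_N)\ge N^{-1/400}$.
\end{assumption}

\begin{theorem}[Global derivation]\label{thm:LLN}
Under Assumption~\ref{ass}, for all $T,r>0$,
\[
\lim_{N\to\infty}\bP^N\big(\sd(\mu^N,\Sol_T(\fin))\ge r\big)=0.
\]
If $\fin\le Ce^{-c|v|^2}$ for some $C,c>0$, this probability is at most $e^{-c'N}$ for some $c'>0$ and all large $N$.
\end{theorem}

No smallness, regularity or positivity is required of $\fin$.

A \emph{regular curve} is a curve of probability densities $f\in C^1([0,T];\cS)$, where $\cS$ is the Schwartz space on $\cX$. For such a curve we set
\[
I(f)=H(f_0|\fin)+\frac12\inf_W\cJ_T(f,W).
\]
Here $H(\cdot|\cdot)$ is the relative entropy. The infimum is over all measurable symmetric $W$ of finite action satisfying \eqref{TGRE} weakly, with $\inf\emptyset=+\infty$.

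\begin{theorem}[Large deviations]\label{thm:LD}
Let Assumption~\ref{ass} hold, and let $C^{-1}e^{-C|v|^2}\le\fin\le Ce^{-c|v|^2}$ for some $C,c>0$. For every $T>0$ and every regular curve $f$,
\[
\begin{aligned}
&\lim_{r\to0}\liminf_{N\to\infty}\frac1N\log\bP^N\big(\sd(\mu^N,f)<r\big)\\
&\qquad=\lim_{r\to0}\limsup_{N\to\infty}\frac1N\log\bP^N\big(\sd(\mu^N,f)<r\big)=-I(f).
\end{aligned}
\]
\end{theorem}

Thus the GENERIC functional of the classical equation is the exact cost of a fluctuation, on any time interval and arbitrarily far from equilibrium.

\begin{theorem}[Localisation limit]\label{thm:loc}
Let $\fin$ be as in Assumption~\ref{ass}, and let $\sigma_n,\eps_n\in(0,1)$ tend to zero at arbitrary rates. Let $g^n$ be $\cH$-solutions of \eqref{fuzzy} with these parameters and datum $\fin$. Then a subsequence converges, in $C([0,T];\cP)$ and strongly in $L^1((0,T)\times\cX)$, to an element of $\Sol_T(\fin)$.
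\end{theorem}

The main idea is to condition the particle system on the occupation numbers of many small cells at many times. This reveals only $o(N)$ bits of information, so it does not affect exponential rates. The conditioned system is almost chaotic even at the scale $\sigma$. Its one-particle density is a deterministic curve, which solves a controlled fuzzy equation up to errors that survive renormalisation and tend to zero. All three theorems then rest on one stability result, Theorem~\ref{thm:stab}. The lower bound in Theorem~\ref{thm:LD} needs in addition a control that switches itself off in dense regions.

Several ingredients are borrowed. The compactness argument follows Lions and Villani \cite{Lio94,Vil96}, and the commutation of $\sR$ with Gaussian convolution is from \cite{DH26}. The scaling is a moderate interaction in the sense of \cite{Oel85}. Conditioning on few bits is inspired by the low-complexity decompositions of \cite{Eld18,Aus19}. Exponential martingales and Feynman--Kac bounds are used as in \cite{KOV89}, and the lower bound uses the relative entropy method \cite{Yau91,JW18}.

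Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:loc} proves the stability result and Theorem~\ref{thm:loc}. Section~\ref{sec:upper} proves Theorem~\ref{thm:LLN} and the upper bound in Theorem~\ref{thm:LD}, and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:outlook} discusses what remains open.

\section{Preliminaries}\label{sec:pre}

Constants $C,c>0$ may change between lines. They never depend on $N$, $n$, $\sigma$ or $\eps$.

\subsection{Kernel assumptions}\label{sec:kernel}
With $\langle x\rangle=(1+|x|^2)^{1/2}$, we take the kernel of \cite{DH25}, parametrised by its range:
\[
\kappa_\sigma(x)=c\,\sigma^{-3}\sum_{m\in\mathbb Z^3}\exp\big(-\langle(x+m)/\sigma\rangle\big),\qquad \int_{\T^3}\kappa_\sigma=1.
\]
It satisfies $|\nabla\kappa_\sigma|\le\kappa_\sigma/\sigma$ and $\kappa_\sigma\le C\sigma^{-3}$, and $\kappa_\sigma\ge c\sigma^{-3}$ for $|x|\le2\sigma$. If $0<h\le\min(\sigma,\eps)$, then
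\begin{equation}\label{kbounds}
|\nabla\log k|\le Ch^{-1},\qquad k|z|^2\le Ch^{-4},\qquad k|z|\le Ch^{-5}.
\end{equation}
We write $a_\eps(z)=\alpha_\eps|z|^2\Pi_{z^\perp}$ and $b_\eps=\nabla\cdot a_\eps=-2\alpha_\eps z$. The function $-(8\pi)^{-1}\nabla\cdot b_\eps$ is an approximation of the identity. As $\eps\to0$, $a_\eps\to a_0$ and $b_\eps\to b_0$ in $L^1+L^\infty$.

\subsection{Notations}
We use $\sR$, $\bn$ and $\Div$ also for functions of $(y,y_*)\in\cX^2$. In that case symmetric means invariant under $y\leftrightarrow y_*$, and $\Div$ integrates over $y_*$. The components of $\sR$ are divergence-free vector fields that rotate $z$ and fix $x$, $x_*$ and $v+v_*$. In particular, $\sR k=0$. They commute with convolution by $G_\delta(v)G_\delta(v_*)$, where $G_\delta$ is the centred Gaussian of covariance $\delta^2\mathrm{Id}$. Indeed, this kernel is a function of $v+v_*$ times a radial function of $z$.

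For a curve $g$ in $\cP$ and a test function $\phi\in C^\infty([0,T];\cS)$, set
\[
\ell_g(\phi)=\langle g_T,\phi_T\rangle-\langle g_0,\phi_0\rangle-\int_0^T\langle g_t,\cT\phi\rangle\dd t .
\]
For a finite symmetric measure $F\ge0$ on $\cX^2$, set
\begin{equation}\label{Ddual}
\sD(F)=\sup_{\zeta\in C_c^\infty}\int k\big(-\sR\cdot\zeta-\tfrac12|\zeta|^2\big)\dd F .
\end{equation}
By the Riesz theorem, $\sD(F)<\infty$ if and only if $\sR F=\xi F$ with $\xi\in L^2(kF)$. In that case $\sD(F)=\frac12\int k|\xi|^2\dd F$. The same holds for $\int_0^t\sD(F_s)\dd s$ with time-dependent $\zeta$. For a general density $f$, we define $\cD(f)$ by the same formula at each $x$, followed by integration in $x$. There $k$ is replaced by $\alpha$, $F$ by $f(x,\cdot)\otimes f(x,\cdot)$, and $\zeta$ is supported in $\{z\ne0\}$.

We repeatedly use the entropy inequality
\begin{equation}\label{ent}
\E_\bQ Z\le H(\bQ|\bP)+\log\E_\bP e^Z .
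\end{equation}

\subsection{Notions of solution}
Let $\cB$ be the set of smooth concave functions $\beta$ on $[0,\infty)$ with $\beta(0)=0$ and $\beta'$ compactly supported. For $\beta\in\cB$, let $\Gamma(s)=\int_0^s\sqrt{-\beta''}$. We write $\bar a=a_0*_vf$ and $\bar b=b_0*_vf$.

\begin{definition}\label{def:sol}
A curve of probability densities $f\in C([0,T];\cP)$ belongs to $\Sol_T(\fin)$ if the following hold.
\begin{enumerate}
\item $f_0=\fin$, the momentum is constant, and for all $t$
\[
\int|v|^2f_t\le\int|v|^2\fin,\qquad \cH(f_t)+\int_0^t\cD(f_s)\dd s\le\cH(\fin).
\]
\item For every $\beta\in\cB$, we have $\Gamma(f)(t,x,\cdot)\in H^1_{\rm loc}$ for almost every $(t,x)$. Moreover, in the sense of distributions on $(0,T)\times\cX$,
\begin{equation}\label{renorm}
\begin{aligned}
\cT\beta(f)\ge{}&\nabla_v^2:\big(\bar a\beta(f)\big)-2\nabla_v\cdot\big(\bar b\beta(f)\big)-8\pi f\big(\beta(f)-f\beta'(f)\big)\\
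&+\bar a\nabla_v\Gamma(f)\cdot\nabla_v\Gamma(f),
\end{aligned}
\end{equation}
and the last term is locally integrable.
\end{enumerate}
\end{definition}

Up to the choice of the class of nonlinearities, this is the notion of \cite{Vil96,AV04}. The difference between the two sides of \eqref{renorm} is the defect measure. For a regular curve it vanishes, by conservation of mass.

An \emph{$\cH$-solution} of \eqref{fuzzy} is a curve of probability densities $g\in C([0,T];\cP)$ satisfying (1), with $\sD(g_s\otimes g_s)$ in place of $\cD$, and
\[
\ell_g(\phi)=-\frac12\int_0^T\!\!\int k\,\sR(gg_*)\cdot\bn\phi\qquad\text{for all test functions }\phi.
\]

We shall use the following standard form of the velocity averaging lemma \cite{DLM91,PS98}. It follows from the $L^p$ statements there, since $L^1$ embeds locally and compactly in $W^{-1/2,p}$ for $p>1$ close to $1$.

\begin{lemma}\label{lem:avg}
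Let $u_n$ be bounded in $L^\infty((0,T)\times\cX)$. Suppose that $\cT u_n=\sum_{|m|\le2}\partial_v^mG_{m,n}$ with $G_{m,n}$ bounded in $L^1_{\rm loc}$. Then, for $\psi\in C_c^\infty(\R^3)$, the averages $\int u_n\psi\dd v$ are relatively compact in $L^1((0,T)\times\T^3)$.
\end{lemma}

\subsection{The functional on regular curves}

\begin{lemma}\label{lem:regular}
Let $f$ be a regular curve. If $W$ has finite action and solves \eqref{TGRE}, then
\begin{equation}\label{square}
\cJ_T(f,W)=\frac14\int_0^T\!\!\int\frac{|W+\alpha\sR(ff_*)|^2}{\alpha ff_*}.
\end{equation}
Moreover,
\begin{equation}\label{dual}
\frac12\inf_W\cJ_T(f,W)=\sup_{\phi\in C_c^\infty((0,T)\times\cX)}\Big\{\Lambda(\phi)-\frac12\int_0^T\!\!\int\alpha ff_*|\bn\phi|^2\Big\},
\end{equation}
where $\Lambda(\phi)=\int_0^T\!\int(\cT f-Q(f,f))\phi$.
\end{lemma}

\begin{proof}
Taylor's formula and $f\ge0$ give $|\nabla_vf|^2\le Cf\sup_{|w-v|\le1}(f+|\nabla_v^2f|)(x,w)$. So $|\nabla_vf|^2/f$ decays rapidly, and $\int|z|^{-1}ff_*|\nabla_v\log f|^2$ is bounded in time. Test \eqref{TGRE} with $\log(1+f/\theta)\in\cS$ and let $\theta\to0$. By conservation of mass and dominated convergence,
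\[
\cH(f_T)-\cH(f_0)=\frac12\int_0^T\!\!\int W\cdot\bn\log f.
\]
This gives \eqref{square}. Equation \eqref{TGRE} says that $\Lambda(\phi)=\frac12\int(W+\alpha\sR(ff_*))\cdot\bn\phi$. Hence \eqref{dual} follows from the Riesz theorem.
\end{proof}

The right-hand side of \eqref{dual} is the inhomogeneous version of the action predicted in \cite{FB21}.

\section{Stability under localisation}\label{sec:loc}

Let $\sigma_n,\eps_n\to0$ and $0<h_n\le\min(\sigma_n,\eps_n)$. We often omit the index $n$. Let $P$ be convolution on $\cX$ with $\kappa_{h^2}(x)G_{h^3}(v)$, and let $\PP=P\otimes P$.

\begin{definition}\label{def:chaotic}
A sequence $(g^n,F^n,u^n)$ is \emph{almost chaotic} if the following hold.
\begin{enumerate}
\item $g^n\in C([0,T];\cP)$. Each $F^n_t$ is a symmetric probability measure on $\cX^2$ with marginals $g^n_t$, and $\sR F^n=\xi^nF^n$. The field $u^n$ is symmetric, and for all test functions $\phi$
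\begin{equation}\label{controlled}
\ell_{g^n}(\phi)=\frac12\int_0^T\!\!\int k\,(u^n-\xi^n)\cdot\bn\phi\dd F^n_t\dd t .
\end{equation}
\item The quantities $\sup_t\big(\cH(g^n_t)+\langle g_t^n,|v|^2\rangle\big)$, $\int_0^T\sD(F^n_t)\dd t$ and
\[
\sfc_n:=\frac18\int_0^T\!\!\int k|u^n|^2\dd F^n_t\dd t
\]
are bounded in $n$.
\item $\sup_t\|\PP F^n_t-Pg^n_t\otimes Pg^n_t\|_{W^{1,1}(\cX^2)}\le Ch^{28}$.
\end{enumerate}
\end{definition}

\begin{theorem}[Stability]\label{thm:stab}
Every almost chaotic sequence has a subsequence along which $g^n\to f$ in $C([0,T];\cP)$ and $Pg^n\to f$ in $L^1((0,T)\times\cX)$. Along this subsequence:
\begin{enumerate}
\item[(a)] for all $t$, $\cH(f_t)\le\liminf\cH(g^n_t)$ and $\int_0^t\cD(f_s)\dd s\le\liminf\int_0^t\sD(F^n_s)\dd s$;
\item[(b)] if $\sfc_n\to0$, then $f$ satisfies part (2) of Definition~\ref{def:sol};
\item[(c)] if $f$ is a regular curve, then $\frac12\inf_W\cJ_T(f,W)\le\liminf\sfc_n$.
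\end{enumerate}
\end{theorem}

\subsection{Regularisation}
Set $f^n=Pg^n$, $\widetilde F=\PP F^n$ and $\hat f^n=\kappa_\sigma*_xf^n$. Let
\[
\bar a^n=a_\eps*_v\hat f^n,\qquad \bar b^n=b_\eps*_v\hat f^n,\qquad \bar c^n=\nabla_v\cdot\bar b^n.
\]
The density $f^n$ is positive, smooth in $y$, and absolutely continuous in $t$. We have $\cH(f_t^n)\le\cH(g_t^n)$ and $\sd(f^n,g^n)\to0$. Together with the energy bound, this gives $\sup_{n,t}\int f_t^n(|v|^2+|\log f_t^n|)<\infty$.

\begin{lemma}\label{lem:reg}
We have $\int_0^t\sD(\widetilde F_s)\dd s\le(1+Ch)\int_0^t\sD(F^n_s)\dd s$. Moreover,
\begin{equation}\label{approx}
\cT f^n=\nabla_v\cdot\big(\bar a^n\nabla_vf^n-\bar b^nf^n-J^n+E^n\big),\qquad J^n=\int W^n\times z\dd y_*,
\end{equation}
where $W^n$ is symmetric and, for every $K>0$,
\begin{equation}\label{errors}
\frac18\int_0^T\!\!\int\frac{|W^n|^2}{kf^nf^n_*}\le\sfc_n+o(1),\qquad
\int_0^T\!\!\int|E^n|\big(1+|\nabla_vf^n|\mathbf 1_{f^n\le K}\big)\to0 .
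\end{equation}
\end{lemma}

\begin{proof}
Write $w=(y,y_*)$, let $\PP(w-w')$ be the kernel of $\PP$, and put $r=k(w)/k(w')$. By \eqref{kbounds}, $|\log r|\le C|w-w'|/h$. The kernel has exponential tails at scale $h^2$. So for small $h$,
\begin{equation}\label{ratio}
\int\PP(w-w')\,r^{\pm1}\dd w\le1+Ch,\qquad \int\PP(w-w')\,(r+r^{-1}-2)\dd w\le Ch^2 .
\end{equation}
For any field $\zeta(w,w')$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Jensen}
\frac1{\widetilde F(w)}\Big|\int\PP(w-w')\,\zeta\dd F^n(w')\Big|^2\le\int\PP(w-w')\,|\zeta|^2\dd F^n(w').
\end{equation}
Since $\sR\widetilde F=\PP[\xi^nF^n]$, the first claim follows from \eqref{ratio} and \eqref{Jensen}.

The identity $vG_\delta=-\delta^2\nabla G_\delta$ gives $\cT Pg^n=P\cT g^n-h^6\nabla_v\cdot\nabla_xf^n$. Since $\bn P\phi=\PP\bn\phi$, equation \eqref{controlled} becomes
\[
\cT f^n=\Div\big(k\sR\widetilde F-\widetilde W\big)-h^6\nabla_v\cdot\nabla_xf^n,
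\]
where
\[
\widetilde W=\PP[ku^nF^n]+\big(k\PP[\xi^nF^n]-\PP[k\xi^nF^n]\big).
\]
We measure the two terms of $\widetilde W$ in the squared norm $\int_0^T\!\int|\cdot|^2/(k\widetilde F)$. By \eqref{ratio} and \eqref{Jensen}, the first is at most $8(1+Ch)\sfc_n$ and the second at most $Ch^2\int_0^T\sD(F^n_t)\dd t$. Put $W^n=\widetilde W\min(1,f^nf^n_*/\widetilde F)$. Then $|W^n|^2/(f^nf^n_*)\le|\widetilde W|^2/\widetilde F$, which gives the first part of \eqref{errors}.

Equation \eqref{approx} now holds with $E^n=E_1+E_2+E_3$, where
\[
E_1=\int k\,\sR(\widetilde F-f^nf^n_*)\times z\dd y_*,\quad
E_2=\int(W^n-\widetilde W)\times z\dd y_*,\quad E_3=-h^6\nabla_xf^n .
\]
By \eqref{kbounds} and almost chaoticity, $\|E_1\|_{L^1}\le Ch^{24}$ and
\[
\|E_2\|_{L^1}\le C\Big(\int_0^T\!\!\int k|z|^2(\widetilde F-f^nf^n_*)_+\Big)^{1/2}\le Ch^{12}.
\]
Since $f^n\ge0$, we have $|\nabla_vf^n|^2\le Cf^n\|\nabla_v^2f^n\|_\infty\le Ch^{-21}f^n$. This proves the second part of \eqref{errors} for $E_1$ and $E_2$. For $E_3$, use $|E_3|\le h^4f^n$ and $\|\nabla_vf_t^n\|_{L^1}\le Ch^{-3}$.
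\end{proof}

\subsection{Compactness}
Let $\beta\in\cB$. Below, $\beta$, $\Gamma$ and their derivatives are evaluated at $f^n$. From \eqref{approx},
\begin{equation}\label{renorm-n}
\cT\beta=\nabla_v^2:(\bar a^n\beta)-2\nabla_v\cdot(\bar b^n\beta)+\bar c^n(\beta-f^n\beta')-\nabla_v\cdot\big(\beta'(J^n-E^n)\big)+\Xi^n,
\end{equation}
where
\[
\Xi^n=q^n-|\beta''|(J^n-E^n)\cdot\nabla_vf^n,\qquad q^n=\bar a^n\nabla_v\Gamma\cdot\nabla_v\Gamma.
\]
Let $j^n=\int|W^n|^2/(kf^nf^n_*)\dd y_*$, so that $\|j^n\|_{L^1}\le8\sfc_n+o(1)$. By the Cauchy--Schwarz inequality, $|J^n\cdot e|^2\le j^nf^n\,\bar a^ne\cdot e$ for every $e\in\R^3$. Hence, for $\lambda\in(0,1]$,
\begin{equation}\label{Young}
|\beta'J^n|\le C_\beta\sqrt{j^n|\bar a^n|},\qquad
|\Xi^n-q^n|\le\lambda q^n+\frac{f^n|\beta''|}{4\lambda}\,j^n+o(1),
\end{equation}
where $o(1)$ tends to zero in $L^1$ by \eqref{errors}.

The coefficients $\bar a^n,\bar b^n,\bar c^n$ are bounded in $L^\infty_tL^1_{\rm loc}$. Integrate \eqref{renorm-n} against a nonnegative function in $C_c^\infty(\R^3_v)$, and use \eqref{Young} with $\lambda=1/2$. This shows that
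\begin{equation}\label{qbound}
q^n\text{ and }\Xi^n\text{ are bounded in }L^1([0,T]\times\T^3\times B_R)\text{ for every }R.
\end{equation}

For $K>2$, choose $\beta_K\in\cB$ with $\beta_K(s)=s$ for $s\le K$, $\beta_K'(s)=0$ for $s\ge K^2$, and $s|\beta_K''(s)|\le2/\log K$. The entropy bound and \eqref{Young} with $\lambda=1$ give, for $\beta=\beta_K$,
\begin{equation}\label{betaK}
\sup_t\|f^n_t-\beta_K(f^n_t)\|_{L^1}\le\frac C{\log K},\qquad
\limsup_n\|(\Xi^n)_-\|_{L^1}\le\frac C{\log K}.
\end{equation}
Finally, let $\chi_R(v)=\chi(|v|/R)$, where $\chi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\medskip\noindent\textbf{Compactness in time.}
Let $\phi\in C_c^\infty(\cX)$ with $0\le\phi\le1$, and let $s<t$. By \eqref{renorm-n}, \eqref{Young} and \eqref{betaK},
\[
\int(f^n_t-f^n_s)\phi\ge-C_{K,\phi}\sqrt{t-s}-\frac C{\log K}-o(1),
\]
where $o(1)$ is uniform in $s$ and $t$. For large $R$, the same bound applies to $\chi_R-\phi$. Conservation of mass and the energy bound give $|\int(f_t^n-f_s^n)\chi_R|\le CR^{-2}$. So we also obtain an upper bound, and $t\mapsto\int f^n_t\phi$ is asymptotically equicontinuous. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,T];\cP)$. The limit $f$ is a curve of densities, and $\cH(f_t)\le\liminf\cH(g^n_t)$.

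\medskip\noindent\textbf{Strong compactness.}
By \eqref{qbound}, Lemma~\ref{lem:avg} applies to $\beta_K(f^n)$. With \eqref{betaK} and the energy bound, it follows that $\int f^n\psi\dd v\to\int f\psi\dd v$ in $L^1_{t,x}$ for every $\psi\in C_b(\R^3)$. The same then holds for $\hat f^n$.

The matrix $a_1$ is bounded and Lipschitz, and $a_\eps\ge a_1$. Along a subsequence, for almost every $(t,x)$, we therefore have
\[
\bar a^n\ge a_1*_v\hat f^n\to a_1*_vf\quad\text{locally uniformly in }v.
\]
Where $\rho:=\int f\dd v>0$, the limit is continuous in $v$ and positive definite, because a density cannot be concentrated on a line. Fix $R$. By Egorov's theorem, there are sets $\Omega\subset\{\rho>0\}$ with $|\{\rho>0\}\setminus\Omega|$ arbitrarily small, such that $\bar a^n\ge c_{\Omega,R}\mathrm{Id}$ on $\Omega\times B_R$ for large $n$.

Apply \eqref{qbound} to a function $\beta$ with $\beta''\le-1$ on $[0,K^2]$. It shows that $\nabla_v\beta_K(f^n)$ is bounded in $L^2(\Omega\times B_R)$. So $\beta_K(f^n)$ is close to its mollifications in $v$ on $\Omega\times B_{R-1}$, uniformly in $n$. Each of these mollifications is relatively compact in $L^1_{\rm loc}$, by Lemma~\ref{lem:avg}. By \eqref{betaK}, $f^n\to f$ in $L^1(\Omega\times B_{R-1})$.

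On $\{\rho=0\}\times\R^3$, the nonnegative functions $f^n$ tend to zero in $L^1$. Uniform integrability and the energy bound now give $f^n\to f$ in $L^1((0,T)\times\cX)$. Consequently $\hat f^n\to f$ in $L^1$, and
\begin{equation}\label{coeff}
\bar a^n\to\bar a,\qquad\bar b^n\to\bar b,\qquad\bar c^n\to-8\pi f\qquad\text{in }L^1([0,T]\times\T^3\times B_R).
\end{equation}
We pass to a subsequence along which these limits also hold almost everywhere.

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
(a) Put $\widehat F^n=\int\kappa_\sigma(x-x_*)\widetilde F\dd x_*$. By almost chaoticity, $\|\widehat F^n-f^n\hat f^n_*\|_{L^1}\le Ch^{25}$. So along a subsequence, $\widehat F^n(t,x,\cdot)\to ff_*$ in $L^1(\R^6)$ for almost every $(t,x)$. By convexity,
\[
\frac12\int\alpha_\eps\frac{|\sR\widehat F^n|^2}{\widehat F^n}\dd x\dd v\dd v_*\le\sD(\widetilde F).
\]
The dual formula \eqref{Ddual} gives lower semicontinuity at almost every $(t,x)$. Fatou's lemma and Lemma~\ref{lem:reg} conclude.

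(b) By \eqref{coeff}, the left-hand side of \eqref{renorm-n} and the first three terms on the right converge in distributions. Since $\sfc_n\to0$, the fourth term tends to zero by \eqref{Young} and \eqref{errors}. For the same reason, $\Xi^n\ge(1-\lambda)q^n-o(1)$ for each $\lambda$.

On each set $\Omega\times B_R$ as above, $\nabla_v\Gamma(f^n)\rightharpoonup\nabla_v\Gamma(f)$ in $L^2$, and $\bar a^n\to\bar a$ almost everywhere. By Egorov's theorem and weak lower semicontinuity, for every test function $\phi\ge0$,
\[
\int\phi\,\bar a\nabla_v\Gamma(f)\cdot\nabla_v\Gamma(f)\le\liminf\int\phi\,q^n.
\]
Here we have used that the integrand on the left vanishes where $\rho=0$. Letting $\lambda\to0$ gives \eqref{renorm}.

(c) Let $\phi\in C_c^\infty((0,T)\times\cX)$ and $M=\|\phi\|_\infty$. For large $R$, the function $\psi=M\chi_R-\phi$ is nonnegative. Take $K>\sup f$, and integrate \eqref{renorm-n} with $\beta=\beta_K$ against $\psi$ over $[0,T]\times\cX$. We have $\beta_K(f)=f$ and $\beta_K'(f)=1$. Using \eqref{betaK} for $\Xi^n$ and for the terms at $t=0,T$, we find
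\[
\Lambda(\psi)\ge\limsup_n\int_0^T\!\!\int\beta_K'(f^n)J^n\cdot\nabla_v\psi-\frac{CM}{\log K}.
\]
Put $A^n=\beta_K'(f^n)\nabla_v\psi$. By symmetry and Young's inequality, the integral equals
\[
\frac12\int W^n\cdot\big(z\times(A^n-A^n_*)\big)\ge-\sfc_n-o(1)-\frac12\int kf^nf^n_*|z\times(A^n-A^n_*)|^2 .
\]
The last term, without its sign, equals
\[
\int f^n\,\bar a^nA^n\cdot A^n-\int f^nA^n\cdot\big(a_\eps*_v\kappa_\sigma*_x(f^nA^n)\big).
\]
The fields $A^n$ and $f^nA^n$ are bounded, are supported in a fixed compact set, and converge almost everywhere. By \eqref{coeff}, this expression tends to $\frac12\int\alpha ff_*|\bn\psi|^2$. Letting $K\to\infty$, we obtain
\[
-\Lambda(\psi)-\frac12\int_0^T\!\!\int\alpha ff_*|\bn\psi|^2\le\liminf\sfc_n .
\]
As $R\to\infty$, both $\Lambda(\chi_R)$ and $\int\alpha ff_*|\bn\chi_R|^2$ tend to zero, because $f$ is regular. So we may replace $\psi$ by $-\phi$, and \eqref{dual} concludes.
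\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}
Take $F^n=g^n\otimes g^n$ and $u^n=0$. Choose $h_n\le\min(\sigma_n,\eps_n)$ so small that $\|Pg^n-g^n\|_{L^1((0,T)\times\cX)}\le1/n$. This sequence is almost chaotic, and $\sfc_n=0$. Parts (a) and (b) of Theorem~\ref{thm:stab} give the entropy inequality and \eqref{renorm}. The energy inequality and the conservation of momentum pass to the limit by the energy bound.\qed

\section{Concentration and the upper bound}\label{sec:upper}

From now on $h=\min(\sigma_N,\eps_N)$ and $\mu=\mu^N$. The generator of \eqref{particles} is
\[
L=\sum_iv_i\cdot\nabla_{x_i}+\frac1N\sum_{i<j}k(y_i,y_j)\,\sR_{ij}\cdot\sR_{ij},
\]
where $\sR_{ij}$ acts on the pair $(y_i,y_j)$. The coefficients are smooth and $\sum_i|v_i|^2$ is conserved. Hence the Feynman--Kac formula, with a smooth potential and a terminal datum in $C_c^\infty$, gives a smooth compactly supported solution of the backward equation \cite{Kun90}.

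\subsection{Exponential estimates}

\begin{lemma}\label{lem:exp}
Let $\bQ$ be a law on particle trajectories. Suppose that $\mathsf e:=H(\bQ|\bP^N)/N$ and $\E_\bQ\langle\mu_0,|v|^2\rangle$ are at most $C$. Put $g_t=\E_\bQ\mu_t$ and $F_t=\E_\bQ[\mu_t\otimes\mu_t]$.
\begin{enumerate}
\item[(a)] Let $\tau\in[1/N,1]$ and $t_m=m\tau$. Then
\[
\E_\bQ\max_m\sup_{t\in[t_m,t_{m+1}]\cap[0,T]}d(\mu_t,\mu_{t_m})\le Ch^{-5}\sqrt\tau.
\]
\item[(b)] Suppose that $\langle\mu_0,\log\fin\rangle\le H_0$ holds $\bQ$-almost surely. Then, for $\lambda\in(0,\frac12]$ and $t\le T$,
\[
\cH(g_t)+(1-\lambda)\int_0^t\sD(F_s)\dd s\le H_0+\mathsf e/\lambda .
\]
\item[(c)] In the situation of (b), there is a symmetric field $u$ such that $(g,F,u)$ satisfies \eqref{controlled} and
\[
H(g_0|\fin)+\frac18\int_0^T\!\!\int k|u|^2\dd F_t\dd t\le\mathsf e.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{kbounds}, the It\^o drift of $V_i$ is at most $Ch^{-5}$. Let $M_i$ be the martingale part of $V_i$ under $\bP^N$. For each of the $8^N$ choices of $s_i\in\{\pm1\}^3$, the quadratic variation of $\sum_is_i\cdot M_i$ grows at rate at most $CNh^{-4}$. Put
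\[
Z=\max_m\sup_{t\in[t_m,t_{m+1}]}\sum_i|M_i(t)-M_i(t_m)|.
\]
Doob's inequality and a sum over $m$ and over the signs give $\E_{\bP^N}\exp(h^2\tau^{-1/2}Z)\le e^{CN}$. By \eqref{ent}, $\E_\bQ Z\le CNh^{-2}\sqrt\tau$. The displacement of the positions is controlled by the conserved energy.

(b) Let $\zeta\in C_c^\infty([0,T]\times\cX^2;\R^3)$ be symmetric. Let $\psi$ be such that $\psi+\langle v\rangle$ is bounded and continuous and $\int e^\psi=1$. Put $q=1/\lambda$ and
\[
U=k\Big(\sR\cdot\zeta+\frac{|\zeta|^2}{4(1-\lambda)}\Big),\qquad V=\frac\lambda N\sum_{i<j}U(s,y_i,y_j).
\]
Let $w\ge0$ solve $\partial_sw+Lw=Vw$ on $[0,t]$, with $w_t\in C_c^\infty$ and $w_t\le\prod_ie^{\lambda\psi(y_i)}$. Integration by parts gives
\[
\frac1q\frac{\dd}{\dd s}\int w^q=\frac1N\sum_{i<j}\int k\,w^{q-2}\Big(\frac{1-\lambda}\lambda|\sR_{ij}w|^2-w\,\zeta\cdot\sR_{ij}w+\frac{\lambda|\zeta|^2w^2}{4(1-\lambda)}\Big).
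\]
The bracket is a perfect square. So $\|w_0\|_q\le\|w_t\|_q\le1$. By H\"older's inequality, $\int(\fin^{\otimes N})^{1-\lambda}w_0\le1$. The Feynman--Kac formula and monotone convergence now give
\[
\E_{\bP^N}\exp\Big(\lambda N\Big[\langle\mu_t,\psi\rangle-\langle\mu_0,\log\fin\rangle-\frac12\int_0^t\langle\mu_s\otimes\mu_s,U\rangle\dd s\Big]\Big)\le1 .
\]
The diagonal terms in $\mu_s\otimes\mu_s$ only decrease the exponent, since $\sR$ vanishes at $z=0$. Apply \eqref{ent} and take the supremum over $\psi$ and $\zeta$. The supremum over $\psi$ gives $\cH(g_t)$, by the Donsker--Varadhan formula. The supremum over $\zeta$ gives $(1-\lambda)\int_0^t\sD(F_s)\dd s$.

(c) For a test function $\phi$ and $\psi\in C_b(\cX)$, It\^o's formula shows that the exponential of
\[
N\Big[\langle\mu_0,\psi\rangle-\log\int e^\psi\fin+\ell_\mu(\phi)-\frac12\int_0^T\big\langle\mu_t\otimes\mu_t,k\big(\sR\cdot\bn\phi+|\bn\phi|^2\big)\big\rangle\dd t\Big]
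\]
has $\bP^N$-expectation one. By (b), $\sR F=\xi F$ with $\xi\in L^2(kF)$. Using \eqref{ent} and taking the supremum over $\psi$, we get
\[
H(g_0|\fin)+\ell_g(\phi)+\frac12\int_0^T\!\!\int k\big(\xi\cdot\bn\phi-|\bn\phi|^2\big)\dd F_t\dd t\le\mathsf e .
\]
The integration by parts is justified by cut-offs depending on $|v|^2+|v_*|^2$, which $\sR$ annihilates. The Riesz theorem now provides $u$.
\end{proof}

\subsection{Conditioning}\label{sec:cells}
Let $\eta=h^{34}$. Divide $\{|v|\le1/\eta\}\subset\cX$ into cells of positive measure and diameter at most $\eta$, and add the complement as one more cell. This can be done with $n_0\le C\eta^{-9}=Ch^{-306}$ cells. If $\nu,\nu'\in\cP$ give the same mass to each cell, then
\begin{equation}\label{cells}
d(\nu,\nu')\le\eta+\eta^2\langle\nu,|v|^2\rangle .
\end{equation}

\begin{proposition}\label{prop:cond}
Let $\sfc\in[0,\infty)$. Along a sequence $N\to\infty$, let $A_N$ be events with $\bP^N(A_N)\ge e^{-N(\sfc+o(1))}$. Suppose that on $A_N$
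\[
\langle\mu_0,|v|^2\rangle\le E_0+o(1),\qquad\langle\mu_0,\log\fin\rangle\le H_0+o(1).
\]
Then, along a subsequence, there are trajectories in $A_N$ whose empirical measures converge in $C([0,T];\cP)$ to a curve $f$ with the following properties.
\begin{enumerate}
\item[(a)] If $\sfc=0$, $E_0=\int|v|^2\fin$ and $H_0=\cH(\fin)$, then $f\in\Sol_T(\fin)$.
\item[(b)] If $f$ is regular, then $I(f)\le\sfc$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau=h^{78}$. Record the number of particles in each cell at each time $t_m=m\tau\le T$. The logarithm of the number of possible records is at most
\[
Cn_0\tau^{-1}\log(N+1)\le Ch^{-384}\log(N+1)=o(N),
\]
by Assumption~\ref{ass}. Hence there is an event $A_N'\subset A_N$ on which the record is constant and $\bP^N(A_N')\ge e^{-N(\sfc+o(1))}$. Let $\bQ=\bP^N(\cdot\,|A_N')$. Then $\mathsf e\le\sfc+o(1)$. Let $(g^N,F^N,u^N)$ be given by Lemma~\ref{lem:exp}.

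Let $\mu'$ be an independent copy of $\mu$ under $\bQ$. By convexity of $d$, Lemma~\ref{lem:exp}(a) and \eqref{cells},
\begin{equation}\label{close}
\E_\bQ\,\sd(\mu,g^N)\le\E\,\sd(\mu,\mu')\le Ch^{-5}\sqrt\tau+C\eta\le Ch^{34}.
\end{equation}
For $\nu,\nu'\in\cP$ and $l=0,1$, coupling $\nu$ with $\nu'$ gives
\[
\|P\nu-P\nu'\|_{W^{l,1}}\le Ch^{-3-3l}d(\nu,\nu'),\qquad \|P\nu\|_{W^{l,1}}\le Ch^{-3l}.
\]
Since
\[
\PP F^N_t-Pg^N_t\otimes Pg^N_t=\E_\bQ\big[(P\mu_t-Pg^N_t)\otimes P\mu_t\big],
\]
the $W^{1,1}$ norm of the left-hand side is at most $Ch^{-6}h^{34}=Ch^{28}$. Together with Lemma~\ref{lem:exp}, this shows that the sequence is almost chaotic, with
\[
H(g_0^N|\fin)+\sfc_N\le\sfc+o(1).
\]
Let $f$ be the limit given by Theorem~\ref{thm:stab}. By \eqref{close}, $f$ is a limit of empirical measures of trajectories in $A_N$.

Claim (b) follows from Theorem~\ref{thm:stab}(c) and the lower semicontinuity of $H(\cdot|\fin)$.

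In case (a), we have $f_0=\fin$, and Theorem~\ref{thm:stab}(b) applies. The curve $g^N$ has constant momentum and constant energy, and the latter is at most $E_0+o(1)$. This gives the corresponding properties of $f$. Lemma~\ref{lem:exp}(b) and Theorem~\ref{thm:stab}(a) give
\[
\cH(f_t)+(1-\lambda)\int_0^t\cD(f_s)\dd s\le\cH(\fin),
\]
and we let $\lambda\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LLN}}
Let $B_N=\{\sd(\mu,\Sol_T(\fin))\ge r\}$, with the distance to the empty set being infinite. For $\delta>0$, let $C_N(\delta)$ be the event that
\[
\langle\mu_0,|v|^2\rangle\le\int|v|^2\fin+\delta\quad\text{and}\quad\langle\mu_0,\log\fin\rangle\le\cH(\fin)+\delta.
\]
By the law of large numbers, $\bP^N(C_N(\delta))\to1$. If $\fin\le Ce^{-c|v|^2}$, the convergence is exponentially fast, by Chernoff's bound.

If the first assertion fails, then $\bP^N(B_N)\ge c>0$ along a subsequence. If the second fails, then $\bP^N(B_N)\ge e^{-o(N)}$ along a subsequence. In either case we can choose $\delta_N\to0$ so slowly that $A_N=B_N\cap C_N(\delta_N)$ has probability at least $\frac12\bP^N(B_N)$. Proposition~\ref{prop:cond}(a) then gives trajectories in $B_N$ whose empirical measures converge to an element of $\Sol_T(\fin)$. This contradicts the definition of $B_N$.\qed

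\subsection{The upper bound in Theorem \ref{thm:LD}}
Let $-\sfc$ be the second limit in the theorem. We must show that $I(f)\le\sfc$, and we may assume that $\sfc<\infty$. Along a subsequence, there are $r_N\to0$ with $\bP^N(\sd(\mu,f)<r_N)\ge e^{-N(\sfc+o(1))}$. Choose $E_0$ so large that $\bP^N(\langle\mu_0,|v|^2\rangle>E_0)\le e^{-N(\sfc+1)}$, and let $H_0=\log\|\fin\|_\infty$. Proposition~\ref{prop:cond}(b), applied to
\[
A_N=\{\sd(\mu,f)<r_N,\ \langle\mu_0,|v|^2\rangle\le E_0\},
\]
gives $I(f)\le\sfc$.\qed

\section{The lower bound}\label{sec:lower}

Let $\fm=c\langle v\rangle^{-6}$, normalised to be a probability density on $\cX$. We call a solution $(f,W)$ of \eqref{TGRE} \emph{admissible} if the following hold:
\begin{itemize}
\item $W$ is smooth, symmetric, and rapidly decreasing in $(v,v_*)$ together with all its derivatives;
\item $f$ is a curve of probability densities, and for some $\theta>0$ we have $f\ge\frac\theta2\fm$ and $f-\theta\fm\in C^\infty([0,T];\cS)$.
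\end{itemize}
For admissible pairs, \eqref{square} holds by direct computation.

\subsection{Approximation of the curve}

\begin{lemma}\label{lem:approx}
Let $f$ be a regular curve, and let $W$ be a grazing rate of finite action for $f$. There are admissible pairs $(f^l,W^l)$ such that
\[
\sd(f^l,f)\to0,\qquad H(f^l_0|\fin)\to H(f_0|\fin),\qquad \limsup_l\cJ_T(f^l,W^l)\le\cJ_T(f,W).
\]
\end{lemma}

\begin{proof}
Gaussian convolution of $W$ need not control the action near $z=0$, where the weight $\alpha^{-1}$ vanishes. We therefore modify the kernel.

Let $\mathbf G$ be convolution in $(v,v_*)$ with $G_\delta\otimes G_\delta$. Its kernel has the form $\mathsf k\,e^s$, where $s=z\cdot z'/(2\delta^2)$, and $\mathsf k$ depends on $z$ and $z'$ only through $|z|$ and $|z'|$. Let $\KK$ be the operator with the symmetric kernel $\mathsf k\,e^s\omega(s)$, where
\[
\omega(s)=1-1/\cosh s,\qquad 0\le\omega(s)\le\min(1,s^2).
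\]
At fixed $x$, the function $\bn\phi$ is even in $z$ and has mean zero on each sphere $|z|=\text{const}$. The even parts of $e^s$ and $e^s\omega(s)$ differ by the constant $1$. Hence
\[
\KK\bn\phi=\mathbf G\bn\phi=\bn(G_\delta*_v\phi),\qquad\text{and so}\qquad\Div\KK W=G_\delta*_v\Div W .
\]
Next, put
\[
m_\delta(z')=\int G_{\sqrt2\delta}(z-z')\,\omega(s)^2|z|^3\dd z.
\]
Using $\omega\le1$ if $|z'|\ge\delta$, and $\omega\le s^2$ if $|z'|\le\delta$, we find
\begin{equation}\label{weight}
m_\delta(z')\le C|z'|^3,\qquad\limsup_{\delta\to0}m_\delta(z')\le|z'|^3 .
\end{equation}

Let $\mathbf J$ be a standard mollification in $(t,x)$ at scale $\delta$, with functions extended by zero outside $[0,T]$. For $\theta\in(0,1)$, put $f^\theta=(1-\theta)f+\theta\fm$ and $\widetilde W=(1-\theta)\KK\mathbf JW$. The field $|z|^2W$ has finite moments of all orders, and every derivative of the kernel of $\KK$ carries a factor $|z'|^2$. So $\widetilde W$ is smooth and rapidly decreasing, with all its derivatives.

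Define $\tilde f$ by $\cT\tilde f+\Div\widetilde W=0$ and $\tilde f_0=f^\theta_0$. Then
\[
\cT(\tilde f-f^\theta)=(1-\theta)\big(G_\delta*_v\mathbf J\cT f-\cT f\big)\to0\quad\text{in }L^1(0,T;\cS)\text{ as }\delta\to0.
\]
So $\tilde f-f^\theta\to0$ in $C([0,T];\cS)$. For small $\delta$, we have $\tilde f\ge(1-\theta)f+\frac\theta2\fm$, and the pair $(\tilde f,\widetilde W)$ is admissible.

Since $\mathbf G\mathbf J(ff_*)\le ff_*+o(1)\fm\fm_*$, we also have $\tilde f\tilde f_*\ge(1-\theta)^2\mathbf G\mathbf J(ff_*)$ for small $\delta$. The Cauchy--Schwarz inequality, \eqref{weight} and Fatou's lemma give
\[
\limsup_{\delta\to0}\int_0^T\cA(\tilde f,\widetilde W)\le\limsup_{\delta\to0}\frac12\int_0^T\!\!\int m_\delta\frac{|W|^2}{ff_*}\le\int_0^T\cA(f,W).
\]
As $\delta\to0$, the entropy and the dissipation of $\tilde f$ converge to those of $f^\theta$.

It remains to let $\theta\to0$. The map $F\mapsto\int\alpha|\sR F|^2/F$ is subadditive and homogeneous of degree one. It is bounded on $f\fm_*$ and on $\fm\fm_*$, by the proof of Lemma~\ref{lem:regular}. Therefore $\cD(f^\theta_t)\le\cD(f_t)+C\theta$. The entropies converge by dominated convergence. So does $H(f^\theta_0|\fin)$, because $|\log\fin|\le C\langle v\rangle^2$. A diagonal argument concludes.
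\end{proof}

\subsection{The controlled particle system}
Fix an admissible pair $(f,W)$, and write $\kappa=\kappa_\sigma$. Put
\[
W^N(y,y_*)=\tfrac12\kappa(x-x_*)\big(W(x,v,v_*)+W(x_*,v,v_*)\big).
\]
Define $f^N$ by $\cT f^N+\Div W^N=0$ and $f^N_0=f_0$. Then $f^N-f\to0$ in $C([0,T];\cS)$, so $f^N\ge c\fm$ for large $N$. The functions
\[
\mathsf v=\frac{W^N}{\kappa f^Nf^N_*},\qquad\Theta=\frac{\sR\cdot W^N}{\kappa f^Nf^N_*},\qquad\nabla_v\log f^N
\]
are bounded together with their derivatives in $(y,y_*)$, uniformly in $N$, and $\mathsf v$ decreases rapidly. Put $\bar\Theta=\int\kappa\,\Theta f^N_*\dd y_*$. Then
\begin{equation}\label{Theta}
\cT\log f^N=-\bar\Theta,\qquad\int\bar\Theta f^N=0 .
\end{equation}

For $\nu\in\cP$, let $\rho_\nu$ be its spatial marginal. Choose $\rho_0\ge1$ with $\rho_{f^N_t}\le\rho_0$ for all $t$ and all large $N$. Define the density cut-off
\[
\chi_\nu(x)=\chi\Big(\frac{\kappa*\rho_\nu(x)}{4\rho_0}\Big),
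\]
and the control
\[
\mathsf w_\nu(y,y_*)=\chi_\nu(x)\chi_\nu(x_*)\frac{\mathsf v}{\alpha_\eps}+\bn\log f^N .
\]
Let $\bQ$ be the law of the system with initial law $f_0^{\otimes N}$ and generator
\[
L^{\mathsf w}=L+\frac1N\sum_{i<j}(k\,\mathsf w_\mu)(y_i,y_j)\cdot\sR_{ij}.
\]
Its coefficients are smooth, and it conserves the energy. By Girsanov's theorem,
\begin{equation}\label{Girsanov}
\frac1NH(\bQ|\bP^N)\le H(f_0|\fin)+\E_\bQ\int_0^T\Phi_t(\mu_t)\dd t,\qquad
\Phi_t(\nu)=\frac18\big\langle\nu\otimes\nu,k|\mathsf w_\nu|^2\big\rangle .
\end{equation}

Let $\mathbf f_t=(f^N_t)^{\otimes N}$. The cut-off $\chi_\mu$ depends only on the positions, so $\sR_{ij}$ does not act on it. The term $\bn\log f^N$ in the control cancels the diffusion acting on $\mathbf f$. Using \eqref{Theta} and $\Theta(y,y)=0$, we obtain
\begin{equation}\label{source}
\partial_t\mathbf f-(L^{\mathsf w})^*\mathbf f=N\,\Sigma_t(\mu)\,\mathbf f,
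\end{equation}
where
\[
\Sigma_t(\nu)=\frac12\big\langle\chi_\nu\nu\otimes\chi_\nu\nu,\kappa\Theta\big\rangle-\langle\nu,\bar\Theta\rangle .
\]
By the bounds of Section~\ref{sec:kernel}, $\Sigma_t$ and $\Phi_t$ are Lipschitz for $d$, with constant $Ch^{-7}$. The cut-off makes the next estimate uniform in $\sigma$.

\begin{lemma}\label{lem:Sigma}
For every probability density $p$, we have $|\Sigma_t(p)|\le CH(p|f^N_t)$.
\end{lemma}

\begin{proof}
Write $\chi=\chi_p$. Put
\[
e(x)=\int\big(\sqrt p-\sqrt{f^N}\big)^2\dd v,\qquad s=\int e\dd x\le H(p|f^N).
\]
By \eqref{Theta},
\[
\Sigma_t(p)=\frac12\big\langle(\chi p-f^N)^{\otimes2},\kappa\Theta\big\rangle-\int(1-\chi)p\,\bar\Theta .
\]
We have $\rho_p\le2\rho_0+2e$. So $\chi\ne1$ implies $\kappa*e>\rho_0$, and $|\{\chi\ne1\}|\le s/\rho_0$. It follows that $\int(1-\chi)\rho_p\le4s$, which bounds the second term.

For the first term, we have $\int|\chi p-f^N|\dd v\le q_1+q_2$, where
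\[
q_1=\rho_0(1-\chi)+2\sqrt{\rho_0e},\qquad q_2=\chi e .
\]
Then $\|q_1\|_2^2\le Cs$ and $\|q_2\|_1\le s$.

Let $B$ be a ball of radius $\sigma$. If $\chi\ne0$ somewhere in $B$, the lower bound on $\kappa$ gives $\int_B\rho_p\le C\sigma^3$. So $\int_B\chi\rho_p\le C\sigma^3$ for every such ball $B$. Since $\kappa$ varies by a bounded factor on these balls, $\kappa*(\chi\rho_p)\le C$. As $q_2\le\chi\rho_p+\rho_0$, we get $\|\kappa*q_2\|_\infty\le C$, and hence $\|\kappa*q_2\|_2^2\le Cs$. Therefore
\[
\int(q_1+q_2)\,\kappa*(q_1+q_2)\le Cs.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:LLN}
We have $\sup_t\E_\bQ\,d(\mu_t,f^N_t)\le Ch^{13}$.
\end{lemma}

\begin{proof}
Let $\mathbf F_t$ be the law of the particles at time $t$ under $\bQ$. Put $\mathsf e(t)=H(\mathbf F_t|\mathbf f_t)/N$. Pair \eqref{source} with the solutions of the backward equation for $L^{\mathsf w}+N\Sigma$. This shows that
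\[
\widetilde\bQ=\exp\Big(N\int_0^t\Sigma_s(\mu_s)\dd s\Big)\bQ
\]
is a probability measure whose marginal at time $t$ is $\mathbf f_t$. Relative entropy decreases when we pass to marginals, so
\begin{equation}\label{relent}
\mathsf e(t)\le\frac1NH(\bQ|\widetilde\bQ)=-\E_\bQ\int_0^t\Sigma_s(\mu_s)\dd s .
\end{equation}

We use the cells of Section~\ref{sec:cells}. Let $p_t$ be the density that is proportional to $f^N_t$ on each cell and gives each cell the same mass as $\mu_t$. Under $\mathbf f_t$, each possible family of occupation numbers has probability at most $e^{-NH(p_t|f^N_t)}$. So the $\mathbf f_t$-expectation of $e^{NH(p_t|f_t^N)}$ is at most $(N+1)^{n_0}$. By \eqref{ent} and Assumption~\ref{ass},
\[
\E_\bQ H(p_t|f^N_t)\le\mathsf e(t)+\frac{n_0\log(N+1)}N\le\mathsf e(t)+Ch^{34}.
\]
By \eqref{cells}, $\E_\bQ\,d(\mu_t,p_t)\le Ch^{34}$. Lemma~\ref{lem:Sigma} and the Lipschitz bound on $\Sigma_t$ turn \eqref{relent} into
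\[
\mathsf e(t)\le C\int_0^t\mathsf e(s)\dd s+Ch^{27}.
\]
Gronwall's lemma gives $\mathsf e(t)\le Ch^{27}$. Pinsker's inequality for $p_t$ and $f_t^N$ concludes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LD}}
Only the lower bound remains. By Lemma~\ref{lem:approx}, it suffices to show that, for every admissible pair $(f,W)$ and every $r>0$,
\begin{equation}\label{goal}
\liminf_{N\to\infty}\frac1N\log\bP^N\big(\sd(\mu,f)<r\big)\ge-H(f_0|\fin)-\frac12\cJ_T(f,W).
\end{equation}
By Lemma~\ref{lem:LLN} and the Lipschitz bound, $\E_\bQ|\Phi_t(\mu_t)-\Phi_t(f^N_t)|\le Ch^6$. Moreover, $\chi_{f^N}=1$ and $\alpha_\eps|\bn\log f^N|^2\le C|z|^{-1}$. By dominated convergence and \eqref{square},
\[
\int_0^T\Phi_t(f^N_t)\dd t\to\frac18\int_0^T\!\!\int\frac{|W+\alpha\sR(ff_*)|^2}{\alpha ff_*}=\frac12\cJ_T(f,W).
\]
So \eqref{Girsanov} gives
\[
\limsup_{N\to\infty}\frac1NH(\bQ|\bP^N)\le H(f_0|\fin)+\frac12\cJ_T(f,W).
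\]
In particular, Lemma~\ref{lem:exp}(a) applies to $\bQ$. Use it with $\tau=h^{12}$, and use Lemma~\ref{lem:LLN} at the times $t_m$. The curves $f^N$ are uniformly Lipschitz for $d$, so we obtain $\E_\bQ\,\sd(\mu,f^N)\le Ch$. Hence the event $O=\{\sd(\mu,f)<r\}$ satisfies $\bQ(O)\to1$. Finally, \eqref{ent} with $Z=-\mathbf 1_O\log\bP^N(O)$ gives
\[
-\bQ(O)\log\bP^N(O)\le H(\bQ|\bP^N)+\log2.
\]
This proves \eqref{goal}.\qed

\section{Further discussion and outlook}\label{sec:outlook}

\subsection{The scaling}
The exponent $1/400$ comes from a crude count of cells, and we have not optimised it. Replacing the local empirical coefficients by their means requires many partners per particle, that is, $N\sigma^3\to\infty$. Reaching this threshold would need a different argument.

The velocity cut-off is used in \eqref{kbounds}. Theorem~\ref{thm:loc} imposes no relation between $\eps_n$ and $\sigma_n$. By a diagonal argument, its convergence in $C([0,T];\cP)$ therefore extends to those solutions of the fuzzy equation with the exact Coulomb kernel that are limits of cut-off solutions.

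\subsection{Irregular curves}
We do not prove that the defect measure in \eqref{renorm} vanishes, nor that $\Sol_T(\fin)$ consists of a single curve. For the latter reason, Theorem~\ref{thm:LLN} gives convergence to the set of solutions.

Theorem~\ref{thm:LD} identifies the rate at every regular curve, but it is not a large deviation principle on all of $C([0,T];\cP)$. Such a principle would require approximating arbitrary curves of finite cost by regular ones, with convergence of $\cJ_T$. This is closely tied to the chain rule for \eqref{TGRE} when the spatial density is unbounded or vanishes, which remains open.

\end{document}
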